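\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Approximation Schemes for Clustering with Minimum Norm of Radii:\\ A Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of covering a finite metric space by at most $k$ balls so that a fixed symmetric norm of the radii is minimized. The norms $\ell_1$, $\ell_2$ and $\ell_\infty$ give Minimum Sum of Radii, Minimum Sum of Squared Radii and $k$-Center. We identify the property of the norm that governs the existence of approximation schemes. Call a norm \emph{growing} if, for some constant $C$, repeating every coordinate $C$ times at least doubles its value.

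If the norm is not growing, there is no polynomial-time $(2-\epsilon)$-approximation unless $\mathrm{FPT}=\mathrm{W}[1]$. If it is growing, we give a deterministic $(1+\epsilon)$-approximation. It runs in quasi-polynomial time in general, and in polynomial time for Lorentz norms, which include the ordered weighted norms and the $\ell_p$ norms. Thus every Lorentz norm either has a PTAS or cannot be approximated below $2$. Likewise, the sum of any fixed nondecreasing convex function of the radii has either a PTAS or no constant-factor approximation. All our algorithms work in arbitrary metrics and use at most $k$ balls.
\end{abstract}

\section{Introduction}
Many clustering problems ask for $k$ balls that cover a set of points, and differ only in how they aggregate the radii. \textsc{$k$-Center} takes the largest radius. It can be approximated within a factor of $2$ \cite{HS85} and no better unless $\mathrm P=\mathrm{NP}$ \cite{HN79}. Since it ignores all radii but one, it tends to split natural clusters. This motivates \textsc{Minimum Sum of Radii} (MSR) and its partitioning variant, \textsc{Minimum Sum of Diameters} (MSD). Models of transmission power lead to \textsc{Minimum Sum of Squared Radii} (MSSR).

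The radius objectives have a common generalization. A \emph{symmetric norm} is a norm $N$ on finitely supported real sequences that is invariant under permutations and sign changes. Such a norm is monotone on nonnegative vectors. We normalize it by $N(1,0,\dots)=1$, so that $\|x\|_\infty\le N(x)\le\|x\|_1$.

\begin{definition}
Fix a symmetric norm $N$. In \textsc{Minimum Norm of Radii} (MNR), the input consists of clients $X$, possible centers $F$, a metric $d$ on $X\cup F$ and an integer $k$. A ball is a pair $(v,r)$ with $v\in F$ and $r\ge0$, and it covers the clients within distance $r$ of $v$. The goal is to cover $X$ by at most $k$ balls so that the norm $N$ of the vector of radii is minimum.
\end{definition}

The most studied cases belong to the following family.

\begin{definition}
Fix $\alpha\ge1$ and weights $1=w_1\ge w_2\ge\dots\ge0$. The corresponding \emph{Lorentz norm} of a vector $x_1\ge x_2\ge\dots\ge0$ is $(\sum_iw_ix_i^\alpha)^{1/\alpha}$. When $\alpha=1$ it is called an \emph{ordered norm}.
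\end{definition}

We also consider objectives that charge each ball separately.

\begin{definition}
In \textsc{Minimum Sum of Radius Costs} (MSRC), the solutions are those of MNR and the objective is $\sum_i g(r_i)$ for a nondecreasing function $g\ge0$. We say that $g$ has \emph{degree $p$} if $g(ar)\le a^pg(r)$ for all $a\ge1$ and $r\ge0$.
\end{definition}

For MSR, the polynomial-time ratio has dropped from $3.504$ \cite{CP04} to $3.389$ \cite{FJ24} and then to $3+\epsilon$ \cite{BERW24}. There is a quasi-polynomial approximation scheme \cite{GKKPV10}, and Friggstad and Jamshidian \cite{FJ24} single out the existence of a PTAS as a major open problem. For MSSR they obtain the ratio $11.078$. For ordered norms and general symmetric norms, Herold, Kipouridis and Spoerhase \cite{HKS25} obtain $18+\epsilon$ and $O(\log k)$, respectively. These results leave open which objectives can be approximated arbitrarily well and which inherit the hardness of \textsc{$k$-Center}.

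\subsection{Our Contribution}
Write $x^{(C)}$ for the vector obtained by repeating each entry of $x$ exactly $C$ times.

\begin{definition}
A symmetric norm $N$ is \emph{growing} if there is an integer $C$ such that $N(x^{(C)})\ge2N(x)$ for every $x$.
\end{definition}

In Banach space terminology, this says that the upper Boyd index is finite \cite{LT79}. Our main results show that this condition is the dividing line. Throughout, $n=|X\cup F|$.

\begin{theorem}\label{thm:lorentz}
For every growing Lorentz norm, MNR has a deterministic PTAS.
\end{theorem}

\begin{theorem}\label{thm:general}
For every growing symmetric norm and every fixed $\epsilon>0$, MNR has a deterministic $(1+\epsilon)$-approximation with running time $n^{(\log k)^{O(1)}}$.
\end{theorem}

\begin{theorem}\label{thm:hard}
Let $N$ be a computable symmetric norm that is not growing, and let $\epsilon>0$. Unless $\mathrm{FPT}=\mathrm{W}[1]$, MNR has no polynomial-time $(2-\epsilon)$-approximation, even when $F=X$.
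\end{theorem}

Theorems \ref{thm:lorentz} and \ref{thm:hard} determine exactly which Lorentz norms have a PTAS. For example, the ordered norm with $w_i=i^{-\beta}$ has a PTAS for $0\le\beta<1$ and cannot be approximated below $2$ for $\beta\ge1$. For general norms a gap remains: we do not know whether the running time in Theorem \ref{thm:general} can be made polynomial.

Both algorithms call the following result on cost functions that depend on the instance.

\begin{theorem}\label{thm:cost}
For every fixed integer $p\ge1$ and $\epsilon>0$, there is a deterministic polynomial-time $(1+\epsilon)$-approximation for MSRC with any given cost function of degree $p$.
\end{theorem}

\begin{corollary}\label{cor:convex}
Let $g\ge0$ be computable, convex and nondecreasing. If $g(2r)\le Kg(r)$ for some constant $K$ and all $r$, then MSRC has a PTAS. Otherwise it has no polynomial-time constant-factor approximation unless $\mathrm{FPT}=\mathrm{W}[1]$.
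\end{corollary}

In particular, MSR and MSSR have deterministic approximation schemes. The radius and diameter of a cluster are within a factor of $2$, so we also get a $(2+\epsilon)$-approximation for MSD, matching the lower bound of \cite{DMRTW00}.

We count arithmetic operations and evaluations of $g$, $w_i$ and $N$ as single steps, and we suppress factors polynomial in the bit length of the distances. The exponents in our running times are very large, and we have not tried to optimize them.

The main obstacle is that decomposing the metric forces us to duplicate balls, while no extra ball is allowed. For Theorem \ref{thm:cost}, we first spend a small part of the optimum on greedy merges. This produces spare balls and a price $\lambda$ for each. We then build a single hierarchical partition from dual packings, and show that it creates no more duplicates than we can pay for. Theorem \ref{thm:lorentz} follows by smoothing the distribution of the radii, which the growth condition makes almost free. For Theorem \ref{thm:general}, we compute several covers that are good on average and splice them without increasing the number of balls.

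Several ingredients come from earlier work. Guessing the largest balls and tripling tight balls are from \cite{CP04}, and choosing among groups by an extreme point follows \cite{FJ24}. That a region contains few large optimal balls is exploited in \cite{GKKPV10,BV16}, and \cite{BV16} bounds the expected number of cells met by a ball. We also use shifting \cite{HM85}, partitions controlled by ratios of volumes \cite{FRT04}, min-wise hashing \cite{Indyk01}, proxy costs for ordered norms \cite{BSS18,CS19}, region growing \cite{GVY96} and multiplicative weights \cite{AHK12}.

\subsection{Other Related Work}
The closest predecessor of Theorem \ref{thm:cost} is due to Bandyapadhyay and Varadarajan \cite{BV16}. For $g(r)=r^p$ they obtain the ratio $1+\epsilon$ in quasi-polynomial time, using $(1+\epsilon)k$ balls. In Euclidean spaces of fixed dimension, such a bicriteria guarantee is available in polynomial time \cite{BCKK05}. MSR is NP-hard even in planar and doubling metrics \cite{GKKPV10}. Grandoni, Gupta and Yadav \cite{GGY26} recently gave approximation schemes for MSR and MSD with running time exponential in $k$. For general symmetric norms of the radii, \cite{HKS25} also gives a constant-factor approximation that uses $O(k)$ balls. Norms of the client-to-center distances are studied in \cite{BSS18,CS19}.

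\section{Minimum Sum of Radius Costs}\label{sec:cost}
This section proves Theorem \ref{thm:cost}, apart from one lemma whose proof is deferred to Section \ref{sec:labels}. Algorithm \ref{alg:cost} summarizes the procedure.

Assume that $k\le n$ and that distinct points are at distance at least $1$. Let $\Delta$ be the diameter, so $\OPT\le g(\Delta)$. If $\OPT=0$, then either $g\equiv0$ or balls of radius $0$ suffice. So assume $\OPT>0$.

For a ball $B=(v,r)$ we write $g(B)=g(r)$, and we extend this notation additively to collections of balls. We say that $(v,r)$ is \emph{inside} $(v',r')$ if $d(v,v')+r\le r'$. This relation is transitive and implies containment of the covered sets. To \emph{merge into} a ball $A$ is to replace all balls of a cover that are inside $A$ by $A$ itself.

Fix $\eta\le\min\{\epsilon,1\}/3$ with $1/\eta$ an integer. We use the constants
\[
\gamma=\frac{\eta}{126\cdot44^p},\qquad G=\frac{10^6p^2}{\gamma^3},\qquad L=\frac{2(6G)^p}{\gamma},\qquad M=2^L,\qquad t=\frac{6(220GM)^p}{\eta}.
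\]
Note that $M\ge25G^2$. The analysis also uses $\theta=\eta\cdot\OPT$ and $\Psi=44^p\cdot\OPT$, which satisfy $63\gamma\Psi=\theta/2$.

\subsection{Step 1: Pricing an Extra Ball}
\begin{lemma}\label{lem:price}
There are a cover $\cB_1$ of $X$ and a power of two $\lambda\in[\theta/(2n),\theta]$ such that:
\begin{enumerate}
\item[(a)] $g(\cB_1)\le\OPT+2\theta$ and $|\cB_1|<k+1-\theta/(2\lambda)$;
\item[(b)] if $g(A)\le\theta$, then at most $1+g(A)/\lambda$ balls of $\cB_1$ are inside $A$;
\item[(c)] for every ball $A$, the balls of $\cB_1$ inside $A$ have total cost at most $g(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start from an optimal solution, and let $m(A)$ be the number of current balls inside $A$. Call $A$ \emph{available} if $g(A)\le\theta$ and $m(A)\ge2$. Its \emph{price} is $g(A)/(m(A)-1)$. Repeatedly merge into an available ball of least price, until none is available or the balls introduced have total cost at least $\theta$. The cost rises by at most $2\theta$.

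A merge never increases any $m(A')$: if the new ball is inside $A'$, so were the balls it replaced. Hence prices never decrease. Let $\lambda_0$ be the minimum of $\theta$ and the prices of the balls available at the end, and let $s\le k-1$ be the number of balls saved. If $\lambda_0<\theta$, we spent at least $\theta$ at prices at most $\lambda_0$, so $s\lambda_0\ge\theta$. In all cases, therefore, $\theta/\lambda_0\le s+1\le n$. Rounding $\lambda_0$ down to a power of two gives (a) and (b).

Finally, while some $A$ violates (c), merge into it. Such a ball has $m(A)\ge2$ because $g$ is monotone. So the process terminates, and it preserves (a) and (b).
\end{proof}

Let $\cH$ consist of the balls $(v,r)\in\cB_1$ with $g(5r)>\theta$. Each costs more than $\theta/5^p$, so $|\cH|\le2\cdot5^p/\eta$. The algorithm guesses $\cH$ and $\lambda$. Whenever we enumerate balls, it suffices to try radii that are center-to-client distances. There are polynomially many candidates for $\lambda$, since $\OPT$ is within a factor $n$ of the cost of the largest optimal ball.

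Let $X'$ be the set of clients not covered by $\cH$. For the rest of this section, ``client'' means a member of $X'$, and $X'(v,r)$ is the set of clients within distance $r$ of $v$. The \emph{weight} of a ball of radius $r$ is
\[ c(r)=g(r)+\lambda. \]
This function also has degree $p$. A collection of balls of weight $z$ has cost at most $z$ and at most $z/\lambda$ members.

\subsection{Step 2: Setting Aside Isolated Clusters}
The weight of $\cB_1$ may be far larger than $\OPT$. We show that the excess comes from isolated clusters, which the algorithm can recognize.

Let $\sigma\ge1/16$ be the least power of two with $g(16\sigma)\ge\lambda$. It exists because $g(\Delta)\ge\lambda$. Join two clients if their distance is at most $2\sigma$. The \emph{atoms} are the components of this graph that have diameter at most $2\sigma$, together with the individual points of all other components.

Consider a ball $(v,r)$ that covers at least one client. It is \emph{solitary} if $r\le\sigma$ and $X'(v,r)$ is an atom, and \emph{active} otherwise. If $\sigma=1/16$, every such ball with $r\le\sigma$ is solitary. So if an active ball has $r\le\sigma$, then $\sigma>1/16$ and $g(8\sigma)<\lambda$. Consequently, every active ball satisfies
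\begin{equation}\label{eq:tilde}
c(\tilde r)\le2c(r),\qquad\text{where }\tilde r=\max\{r,\sigma\}.
\end{equation}
Call $(v,r)$ \emph{efficient} if every cover of $X'(v,r)$ has weight at least $\gamma c(r)$.

\begin{lemma}\label{lem:ref}
There is a cover $\cB^*$ of $X'$ by solitary and active balls such that:
\begin{enumerate}
\item[(a)] $g(\cB^*)\le g(\cB_1\setminus\cH)+\gamma\Psi$ and $|\cB^*|\le|\cB_1\setminus\cH|+\gamma\Psi/\lambda$;
\item[(b)] its active balls are efficient and have total weight at most $2\Psi$;
\item[(c)] if $g(A)\le\theta$, then the balls of $\cB^*$ inside $A$ have total weight at most $3c(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cB_2$ consist of the balls of $\cB_1\setminus\cH$ that cover a client. We first bound the weight of its active balls. A ball with $r>\sigma$ has $\lambda\le g(16\sigma)\le16^pg(r)$.

Now let $(v,r)\in\cB_2$ be active with $r\le\sigma$. Its client set has diameter at most $2\sigma$ but is not an atom. So some client outside it is within $2\sigma$ of one of its clients. That outside client is covered by another ball $(v',r')\in\cB_2$, and both balls are inside $(v',r'+4\sigma)$. If $r'\le\sigma$, this contradicts Lemma \ref{lem:price}(b), because $g(5\sigma)<\lambda\le\theta$. Hence $r'>\sigma$, and both balls are inside $(v',5r')$. We have $g(5r')\le\theta$ since $(v',r')\notin\cH$. By Lemma \ref{lem:price}(b), at most $5^pg(r')/\lambda$ balls are charged to $(v',r')$ in this way. The active balls of $\cB_2$ therefore have weight at most $(1+16^p+5^p)g(\cB_2)\le\Psi$.

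Remove the inefficient active balls, and add a minimum-weight cover $\cT$ of the union of their client sets. Call the result $\cB^*$. Then $c(\cT)\le\gamma\Psi$, which gives (a). By minimality, every ball of $\cT$ covers a client and is efficient, which gives (b). Also by minimality, the balls of $\cT$ inside any $A$ have weight at most $c(A)$. If $g(A)\le\theta$, Lemma \ref{lem:price} bounds the weight of the balls of $\cB_2$ inside $A$ by $2g(A)+\lambda$. This gives (c).
\end{proof}

\subsection{Step 3: Building a Hierarchy}
For an \emph{offset} $u\in\{0,\dots,L-1\}$, define
\[ b_j=\sigma2^uM^{j-1},\qquad R_j=Gb_j\quad(j\ge1),\qquad R_0=0. \]
Let $J$ be the largest $j\ge1$ with $g(5R_j)\le\theta$, or $0$ if there is none. Since $g(\Delta)>\theta$, we have $R_J<\Delta$, so the algorithm can guess $J$.

\paragraph{Packings.} For each $1\le j\le J$ we compute a vector $y^j\ge0$ on $X'$ satisfying
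\begin{equation}\label{eq:dual}
y^j(X'(v,r))\le c(r)\qquad\text{for all }v\in F\text{ and }r\le b_j.
\end{equation}
Start from zero. For each client that occurs in some constraint, in turn, raise its value as far as possible. At the end, every such client lies in a ball whose constraint is tight.

\paragraph{Labels.} Let $\Lambda=2n(12M)^p/\gamma^2$. Identify $X'\times\{1,\dots,\Lambda\}$ with a subset of $\mathbb Z_P=\{0,\dots,P-1\}$, for a prime $P\in[n\Lambda,2n\Lambda]$. Let $h$ be a polynomial of degree at most $4$ over $\mathbb Z_P$. Writing $a_+=\max\{a,0\}$, give each client $x$ the set
\[
U^j_x=\Big\{(z,i):\ z\in X',\ 1\le i\le\frac{\Lambda\,y^j_z}{c(b_j)}\Big(1-\frac{d(x,z)}{R_j}\Big)_+^{2p}\Big\}.
\]
The \emph{level-$j$ label} of $x$ is the element $e\in U_x^j$ that minimizes $(h(e),e)$ lexicographically. If $U_x^j$ is empty, $x$ has no label. Clients with the same label are within distance $2R_j$.

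\paragraph{Cells.} The cells of level $0$ are the atoms. For $j=1,\dots,J$, choose a representative client in each cell of level $j-1$, and unite the cells whose representatives have the same level-$j$ label. A cell whose representative has no label stays on its own. The resulting sets are the cells of level $j$. By induction they have diameter at most $3R_j$. The only cell of level $J+1$ is the \emph{root} $X'$.

\medskip
The \emph{band} of an active ball $(v,r)\in\cB^*$ is the least $j\in\{1,\dots,J\}$ with $r\le b_j$, or $J+1$ if there is none. For a ball in band $j$, put
\[ r^+=r+5R_{j-1},\qquad\hat r=r^++2\sigma. \]
In every band we have $\tilde r\ge b_j/M$. If $j\le J$, then also $\tilde r\le b_j$ and $\hat r\le4b_j$. The next lemma is proved in Section \ref{sec:labels}.

\begin{lemma}\label{lem:labels}
Let $(v,r)\in\cB^*$ be active and in band $j\le J$. Suppose that
\begin{equation}\label{eq:growth}
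y^j(X'(v,R_j+\hat r))\le3c(5R_j).
\end{equation}
Then every client of $X'(v,\hat r)$ has a level-$j$ label. For uniformly random $h$, the expected number of distinct labels among these clients is at most $1+20\gamma$.
\end{lemma}

\subsection{Step 4: Optimizing over the Hierarchy}
A \emph{structured cover} of an atom is a single ball that covers it. A structured cover of a cell $Q$ of positive level consists of at most $t$ balls \emph{placed at} $Q$, together with a structured cover of each child of $Q$ that these balls do not cover completely.

For every cell and every $k'\le k$, dynamic programming finds a cheapest structured cover with at most $k'$ balls. We enumerate the $n^{O(t)}$ choices of balls to place at the cell, and distribute the remaining number of balls among the uncovered children by a knapsack computation.

\begin{lemma}\label{lem:structured}
For some $u$ and $h$, the root has a structured cover $\cB$ with $g(\cB)\le g(\cB^*)+62\gamma\Psi$ and $|\cB|\le|\cB^*|+62\gamma\Psi/\lambda$.
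\end{lemma}
\begin{proof}
Choose $u$ and $h$ uniformly and independently. Declare the root \emph{live}. At a live cell $Q$ of level $j\ge1$, place a copy $(v,r^+)$ of every active ball $(v,r)\in\cB^*$ in band $j$ with $d(v,Q)\le r+2R_{j-1}$. The children of $Q$ that these copies do not cover completely become live.

If $Q$ is live and has level $1\le j\le J$, then
\begin{equation}\label{eq:far}
d(v,Q)>r+2R_j\qquad\text{for every active }(v,r)\in\cB^*\text{ in a band above }j.
\end{equation}
Indeed, a ball of band $j+1$ that violates \eqref{eq:far} has a copy of radius $r+5R_j$ at the parent of $Q$, and that copy covers $Q$. For higher bands, \eqref{eq:far} is inherited from the parent.

A live atom contains a client missed by the copies at its parent. No ball of band $1$ covers that client, and by \eqref{eq:far} no other active ball does. So a solitary ball of $\cB^*$ covers it, and the client set of this ball is the whole atom. Use this ball for the atom. No solitary ball is used twice.

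\emph{Number of balls at a cell.} By \eqref{eq:tilde} and $\tilde r\ge b_j/M$, each ball of band $j$ has weight at least $c(5R_j)/(2(5GM)^p)$. Suppose $j\le J$. The balls copied at one cell of level $j$ are all inside $(v_0,5R_j)$, where $v_0$ is the center of any of them. By Lemma \ref{lem:ref}(c) there are at most $6(5GM)^p\le t$ of them. At the root we have $c(5R_{J+1})>\theta$, so Lemma \ref{lem:ref}(b) allows at most $4(5GM)^p\Psi/\theta\le t$ balls. Thus the cover is structured.

\emph{Number of copies.} Let $n_B$ be the number of copies of an active ball $B=(v,r)$, and fix $u$. In band $J+1$ we have $n_B\le1$. Suppose $B$ is in band $j\le J$ and is copied for at least one choice of $h$. Then some client $x$ in a live cell of level $j$ is within distance $\hat r$ of $v$. All of $Z=X'(v,R_j+\hat r)$ is within distance $2R_j$ of $x$. By \eqref{eq:far}, every ball of $\cB^*$ that meets $Z$ is solitary or lies in a band at most $j$, and so has radius at most $b_j$. These balls cover $Z$ and are inside $(v,5R_j)$. Now \eqref{eq:dual} and Lemma \ref{lem:ref}(c) give \eqref{eq:growth}, an inequality that does not depend on $h$.

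Each cell receiving a copy of $B$ has a child whose representative lies in $X'(v,\hat r)$, and different cells yield different labels. By Lemma \ref{lem:labels}, we have $\mathbb E_h[(n_B-1)_+]\le20\gamma$ for every $u$ and every active $B$.

\emph{Cost of enlargement.} In band $1$ we have $r^+=r$. In band $j\ge2$, let $\beta=b_{j-1}/r<1$. By convexity of $(1+5G\beta)^p$ in $\beta$,
\[ g(r^+)\le(1+5G\beta)^pg(r)\le(1+(6G)^p\beta)g(r). \]
Different offsets give different values of $b_{j-1}$, each of the form $\sigma2^a<r$ with $a$ an integer. So the values of $\beta$ sum to at most $2$ over all offsets, and $\mathbb E_u[g(r^+)]\le(1+\gamma)g(r)$.

Summing over the active balls of $\cB^*$, let
\[ \Xi=\sum_{B=(v,r)}\big(g(r^+)-g(r)+(n_B-1)_+\,c(r^+)\big). \]
Our cover has cost at most $g(\cB^*)+\Xi$ and at most $|\cB^*|+\Xi/\lambda$ balls. Finally, $\mathbb E[\Xi]\le(\gamma+20\gamma(1+\gamma))\cdot2\Psi\le62\gamma\Psi$.
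\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cost}]
Recall that $63\gamma\Psi=\theta/2$. By Lemmas \ref{lem:price}, \ref{lem:ref} and \ref{lem:structured}, for the correct guesses Algorithm \ref{alg:cost} finds a cover with at most $|\cB_1|+\theta/(2\lambda)<k+1$ balls and cost at most $\OPT+5\theta/2\le(1+\epsilon)\OPT$. There are only $P^5=O(n^5)$ choices of $h$, so the running time is polynomial.
\end{proof}

\begin{algorithm}[ht]
\caption{MSRC Approximation Scheme}\label{alg:cost}
\begin{algorithmic}
\FOR{each guess of $\cH$ and $\lambda$}
\STATE compute $X'$, $\sigma$ and the atoms
\FOR{each choice of $u$, $J$ and $h$}
\STATE compute the packings, labels and cells
\STATE find a cheapest structured cover $\cB$ of $X'$ with at most $k-|\cH|$ balls
\STATE if one exists, record $\cH\cup\cB$
\ENDFOR
\ENDFOR
\RETURN the cheapest recorded solution
\end{algorithmic}
\end{algorithm}

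\section{Minimum Lorentz Norm of Radii}\label{sec:lorentz}
\subsection{Step 1: Smoothing the Radii}\label{sec:smooth}
This step applies to every growing norm and is used again in Section \ref{sec:general}. Let $C\ge2$ be the growth constant and let $q=\log_2C$. Fix a sufficiently small $\delta>0$. Choose integers $b$ and $p\ge2q$ such that
\[ 2^{-b}\le\delta/8,\qquad K:=(1+\delta)^p\ge8(2C)^b/\delta. \]
For a nonnegative vector $x$ and $s>0$, define a count and a smoothed count:
\[ \nu_x(s)=|\{i:x_i\ge s\}|,\qquad\tilde\nu_x(s)=\sum_i\varphi(x_i/s),\qquad\text{where }\varphi(a)=\min\{1,a^p\}. \]
Every nonnegative combination of functions $r\mapsto\varphi(r/s)$ has degree $p$, so Theorem \ref{thm:cost} applies to it. Grouping the entries of $x$ by magnitude gives
\begin{equation}\label{eq:smooth}
\nu_x(s)\le\tilde\nu_x(s)\le\sum_{a\ge0}K^{-a}\,\nu_x\big(s/(1+\delta)^{a+1}\big).
\end{equation}

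Assume $k\ge2$ and $\OPT>0$, as the other cases are trivial. Let $x^*_1\ge\dots\ge x^*_k$ be the optimal radii, padded with zeros. Guess $\rho=x_1^*$, so that $\rho\le\OPT\le k\rho$. Define
\[ s_j=(1+\delta)^j\,\delta\rho/k, \]
and let $D=O(\log k)$ be the least index with $s_D\ge8k\rho/\delta$. Then $\tilde\nu_{x^*}(s_D)\le\delta/8$. In this section and the next, sums over $j$ range from $0$ to $D$.

\subsection{Step 2: Linearizing the Norm}
\begin{proof}[Proof of Theorem \ref{thm:lorentz}]
Let $W(m)=w_1+\dots+w_m$, with $W(0)=0$, and interpolate linearly between integers. Then $W$ is concave and subadditive. Writing $W'$ for its right derivative, we have $mW'(m)\le W(m)$. Moreover,
\[ N(x)^\alpha=\int_0^\infty W(\nu_x(s))\,\mathrm d(s^\alpha). \]
The growth condition on all-ones vectors gives $W(Cm)\ge2W(m)$ for integers $m$. Hence $W(2Cm)\ge2W(m)$ for all real $m\ge0$: use linearity if $m\le1/2$, and $\lceil m\rceil\le2m$ otherwise. It follows that $W(m/K)\le2^{-b}W(m)$. Taking $\delta$ so that $(1+\delta)^\alpha\le2$, we obtain from \eqref{eq:smooth}
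\begin{equation}\label{eq:int}
\int_0^\infty W(\tilde\nu_{x^*}(s))\,\mathrm d(s^\alpha)\le\sum_{a\ge0}2^{-ab}(1+\delta)^{\alpha(a+1)}\OPT^\alpha=(1+O(\delta))\OPT^\alpha.
\end{equation}

Let $m_j$ be $\tilde\nu_{x^*}(s_j)$ rounded up to a power of $1+\delta$. These numbers lie between $(\rho/s_D)^p$ and $2k$. They form a monotone sequence of length $O(\log k)$ over $O(\log k)$ possible values, so we can guess them in polynomial time. Put
\[
h_j=s_{j+1}^\alpha-s_j^\alpha,\qquad\Phi=\sum_jh_jW(m_j),\qquad\Phi'=\sum_jh_jW'(m_j)m_j\le\Phi.
\]
We have $h_j=(1+\delta)^\alpha(s_j^\alpha-s_{j-1}^\alpha)$, and $m_j\le(1+\delta)\tilde\nu_{x^*}(s)$ for $s\le s_j$. So \eqref{eq:int} gives $\Phi\le(1+O(\delta))\OPT^\alpha$.

Apply Theorem \ref{thm:cost}, with accuracy $\delta$, to
\[ g(r)=\sum_jh_jW'(m_j)\,\varphi(r/s_j). \]
Since $\sum_ig(x_i^*)\le\Phi'$, the returned radii $y$ satisfy $\sum_ig(y_i)\le(1+\delta)\Phi'$. No radius reaches $s_D$. Indeed, $m_D<1$ gives $W'(m_D)=1$, so such a ball would cost at least $h_D\ge\delta s_D^\alpha\ge8\,\OPT^\alpha$.

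The interval $[0,s_0]$ contributes at most $ks_0^\alpha\le\delta\,\OPT^\alpha$ to the integral for $N(y)^\alpha$. Bounding $W$ by its tangent at $m_j$ on each remaining interval gives
\begin{align*}
N(y)^\alpha&\le\delta\,\OPT^\alpha+\sum_jh_j\Big(W(m_j)+W'(m_j)\big(\tilde\nu_y(s_j)-m_j\big)\Big)\\
&=\delta\,\OPT^\alpha+\Phi+\sum_ig(y_i)-\Phi'\ \le\ (1+O(\delta))\OPT^\alpha.
\end{align*}
We return the solution of least norm over all guesses.
\end{proof}

\section{Minimum Norm of Radii}\label{sec:general}
A general norm need not be concave in the counts, so the tangent argument is not available. Instead we control all the counts at once. We keep the notation of Section \ref{sec:smooth}, and first show that this is enough.

\begin{lemma}\label{lem:dominate}
Let $1\le\kappa\le2$. If $\nu_y(s)\le\kappa\tilde\nu_x(s)$ for all $s>0$, then $N(y)\le(\kappa(1+\delta)^2+\delta)N(x)$.
\end{lemma}
\begin{proof}
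Sort both vectors in nonincreasing order, and let $\kappa'=\kappa(1+\delta)\le4$. Fix $i$ with $s=y_i>0$. The series in \eqref{eq:smooth} is at least $i/\kappa$. So either its term $a=0$ is at least $i/\kappa'$, or some term $a\ge1$ is at least $\delta2^{-a}i/\kappa'$. In the second case, the choice of $K$ gives $\nu_x(s/(1+\delta)^{a+1})\ge C^{ab}i$. In both cases,
\[ y_i\le(1+\delta)\,x_{\lceil i/\kappa'\rceil}+\sum_{a\ge1}2^{a+1}x_{C^{ab}i}. \]
For every $\ell$,
\[ \sum_{i\le\ell}x_{\lceil i/\kappa'\rceil}\le\int_0^\ell x_{\lceil z/\kappa'\rceil}\,\mathrm dz\le\kappa'\sum_{i\le\ell}x_i. \]
Symmetric norms are monotone under domination of sorted prefix sums \cite{LT79}. Hence the vector $(x_{\lceil i/\kappa'\rceil})_i$ has norm at most $\kappa'N(x)$. The vector $(x_{C^{ab}i})_i$, with each entry repeated $C^{ab}$ times, is entrywise at most $x$. By the growth condition its norm is at most $2^{-ab}N(x)$. The lemma follows from $\sum_{a\ge1}2^{a+1-ab}\le\delta$.
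\end{proof}

\subsection{Step 1: Guessing the Largest Balls}
Let $k_0=(\log k)^{O(1)}$ be a parameter that we fix at the end. If $k\le k_0$, use exhaustive search. Otherwise guess the $k_0$ largest optimal balls. Let $Y$ be the set of clients they miss, which we may assume is nonempty. Let $k'=k-k_0$, and let $z$ be the vector of the remaining optimal radii.

A vector of $i$ ones has norm at least $i^{1/q}/2$, so $x_i^*\le2i^{-1/q}\OPT$. Therefore
\begin{equation}\label{eq:z}
\|z\|_p\le\|z\|_{2q}\le2k_0^{-1/(2q)}\OPT.
\end{equation}
Let $\omega=2(D+1)/\delta$. For each $j$, guess the least multiple $m_j$ of $1/(2\omega)$ that exceeds $\tilde\nu_z(s_j)$. There are $k^{O(\log k)}$ possibilities in all. Define $g_j(r)=\varphi(r/s_j)/m_j$. The remaining optimal balls cover $Y$ and cost at most $1$ under every $g_j$.

\subsection{Step 2: Getting Covers That Are Good on Average}
Let $T=\lceil\omega\ln(D+1)/\delta^2\rceil$. We compute covers $\cS_1,\dots,\cS_T$ of $Y$, each with at most $k'$ balls. In round $i$, let $\pi$ be the probability vector with $\pi_j$ proportional to $\prod_{i'<i}(1+\delta g_j(\cS_{i'})/\omega)$. Obtain $\cS_i$ from Theorem \ref{thm:cost}, with accuracy $\delta$ and cost function
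\[ \sum_j\Big(\pi_j+\frac\delta{D+1}\Big)g_j. \]
Its cost is at most $(1+\delta)^2\le2$. Hence $\sum_j\pi_jg_j(\cS_i)\le(1+\delta)^2$, and $g_j(\cS_i)\le\omega$ for all $j$.

In each round, the sum of the unnormalized weights grows by a factor of at most $\exp(\delta(1+\delta)^2/\omega)$. The final weight of $j$ is at least $(1+\delta)^{\sum_ig_j(\cS_i)/\omega}$. Taking logarithms,
\begin{equation}\label{eq:avg}
\ell_j:=\frac1T\sum_ig_j(\cS_i)\le\frac{\delta^2+\delta(1+\delta)^2}{\ln(1+\delta)}=1+O(\delta).
\end{equation}

These covers use only small balls. If some radius is at least $s_j$, then $m_j\ge1/\omega$. So $\tilde\nu_z(s_j)\ge1/(2\omega)$, and $s_j\le2\omega\|z\|_p$. We will choose $k_0\ge(4\omega)^{2q}$, so that \eqref{eq:z} excludes $j=D$. All radii are then at most
\begin{equation}\label{eq:tau}
s_0+8\omega k_0^{-1/(2q)}\OPT.
\end{equation}

\subsection{Step 3: Combining the Covers}
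\begin{lemma}\label{lem:mix}
Let $\tau>0$ bound all radii in $\cS_1,\dots,\cS_T$, and let $0<\beta<1$. In polynomial time we can cover $Y$ by at most $k'$ balls, of which at most $D+2$ are \emph{exceptional}. The exceptional balls have radius $O(\tau\log(2Tk)/\beta)$. For every $j$, the other balls have total $g_j$-cost at most $\ell_j+3^{p+1}\beta T(D+1)$.
\end{lemma}
\begin{proof}
Treat balls from different covers as distinct. Give each ball $B$ the mass $1/k+\sum_jg_j(B)/(D+1)$. Since every $\ell_j\le2$, the total mass is at most $3T$.

\emph{Forming groups.} While balls remain, pick the center $v$ of one of them. Let $\mu_a$ be the mass of the remaining balls centered within distance $5\tau a$ of $v$. Take the least integer $a\ge0$ with $\mu_{a+1}\le(1+\beta)\mu_a$; then $a\le\log_{1+\beta}(3Tk)$. The balls counted by $\mu_a$ form a \emph{group}, and the other balls counted by $\mu_{a+1}$ are \emph{marked}. Remove both kinds. In the end, the marked mass is at most $3\beta T$, and centers in different groups are more than $5\tau$ apart.

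\emph{Covering the boundaries.} For each client $x\in Y$ and each $i$, fix a ball $A_i(x)\in\cS_i$ that covers $x$. The \emph{leader} of $x$ is a largest ball among $A_1(x),\dots,A_T(x)$. Start with $\mathcal F=\emptyset$. While some client $x$ has a marked leader and is not covered by $\mathcal F$, \emph{select} $x$ and add its leader to $\mathcal F$ with tripled radius.

The added ball covers all clients of every $A_i(x)$. So for each $i$, the selected clients have distinct balls $A_i(x)$, and these balls cover no client missed by $\mathcal F$. In particular, no leader is added twice, and $g_j(\mathcal F)\le3^p(D+1)\cdot3\beta T$.

For a group $Q$, let $Y_Q$ consist of the clients missed by $\mathcal F$ whose leader lies in $Q$. Discard the groups with $Y_Q=\emptyset$. Put $\cS_i(Q)=\{A_i(x):x\in Y_Q\}$. Different sets $Y_Q$ are more than $3\tau$ apart, so no ball is used for two of them. Therefore
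\begin{equation}\label{eq:count}
|\mathcal F|+\sum_Q|\cS_i(Q)|\le|\cS_i|\le k'\qquad\text{for every }i.
\end{equation}

\emph{Choosing a cover for each group.} Consider the polytope of vectors $\xi\ge0$ with
\[
\sum_i\xi_{Q,i}=1\ \ \forall Q,\qquad\sum_{Q,i}\xi_{Q,i}\,g_j(\cS_i(Q))\le\ell_j\ \ \forall j,\qquad\sum_{Q,i}\xi_{Q,i}\,|\cS_i(Q)|\le k'-|\mathcal F|.
\]
By \eqref{eq:count} and the definition of $\ell_j$, it contains $\xi\equiv1/T$. Compute an extreme point. Apart from nonnegativity and one equation per group, there are $D+2$ constraints, so at most $D+2$ groups are fractional. Output $\mathcal F$, the chosen collection $\cS_i(Q)$ for each integral group, and one exceptional ball of radius $(5a+1)\tau$ covering $Y_Q$ for each fractional group. A fractional group contributes at least $1$ to the last constraint, so we use at most $k'$ balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
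Apply Lemma \ref{lem:mix} with $\beta=\delta/(3^{p+1}T(D+1))$, taking $\tau$ to be the maximum of $s_0$ and the radii in the covers. The exceptional balls have total radius at most $\Gamma\tau$, where $\Gamma=(\log k)^{O(1)}$ is at least $1$ and does not depend on $k_0$. Set $k_0=\lceil(8\omega\Gamma/\delta)^{2q}\rceil$. By \eqref{eq:tau} and $k>k_0\ge\Gamma$, the exceptional balls add at most $2\delta\,\OPT$ to the norm.

Let $y$ list the radii of the guessed balls and the non-exceptional balls. By \eqref{eq:avg} and the choice of $m_j$,
\[ \nu_y(s_j)\le(1+O(\delta))\big(\tilde\nu_{x^*}(s_j)+\delta\big). \]
The left side is an integer, so the additive term can be absorbed: $\nu_y(s_j)\le\kappa\tilde\nu_{x^*}(s_j)$ with $\kappa=1+O(\delta)$. In particular, $\nu_y(s_D)=0$. Round each entry of $y$ down to an element of $\{0,s_0,\dots,s_D\}$ to obtain $y'$. Lemma \ref{lem:dominate} applies to $y'$ and $x^*$, and gives
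\[ N(y)\le(1+\delta)N(y')+ks_0\le(1+O(\delta))\OPT. \]
There are $n^{(\log k)^{O(1)}}$ guesses, and each is processed in polynomial time.
\end{proof}

\section{Hardness without Growth}\label{sec:hard}
We use the theorem of Karthik C.~S., Laekhanukit and Manurangsi \cite{KLM19} in the following form. Let $f$ and $f'$ be computable, with $f(\ell)\ge\ell$. Unless $\mathrm{FPT}=\mathrm{W}[1]$, no algorithm with running time $f'(\ell)\,n^{O(1)}$ distinguishes $n$-vertex graphs that have a dominating set of size at most $\ell$ from those that have none of size at most $f(\ell)$.

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Choose an integer $a\ge1$ with $2^{1/a}(2-\epsilon)\le2$, and let $\ell$ be given. Since $N$ is not growing, some $x$ satisfies $N(x^{(\ell^a)})<2N(x)$. Hence one of the vectors $y=x^{(\ell^i)}$, $0\le i<a$, satisfies
\[ N(y^{(\ell)})<2^{1/a}N(y). \]
By continuity we may take $y=(y_1,\dots,y_m)$ to be positive and rational. Exhaustive search finds such a vector in time depending only on $\ell$. Set $k=f(\ell)=\ell m$.

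Given a graph, let $X=F$ consist of $m$ copies of its vertex set. In copy $i$, adjacent vertices are at distance $y_i$, and other distinct vertices are at distance $2y_i$. Points in different copies are at distance $2\|y\|_1\ge2N(y)$. This is a metric.

If the graph has a dominating set of size at most $\ell$, using it in every copy gives $\OPT\le N(y^{(\ell)})$. A $(2-\epsilon)$-approximation then returns a solution of norm below $2N(y)$. In such a solution no ball reaches another copy, and in some copy $i$ all radii are below $2y_i$. The centers in that copy form a dominating set of size at most $k$. So testing the output for such a set distinguishes the two cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
If $g(2r)\le Kg(r)$ for all $r$, convexity gives $rg'(r)\le g(2r)-g(r)\le Kg(r)$. So $g$ has degree $\max\{1,\lceil K\rceil\}$, and Theorem \ref{thm:cost} applies.

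Otherwise, for any proposed ratio $A$ and any $\ell$, we can find a rational $r>0$ with $g(2r)>A\ell g(r)$. Use one copy of the graph, with distances $r$ and $2r$, and set $k=\ell$. If a dominating set of size at most $\ell$ exists, an $A$-approximation uses only radii below $2r$. Its centers then form such a set.
\end{proof}

\section{Bounding the Number of Labels}\label{sec:labels}
We return to the notation of Section \ref{sec:cost}.

\begin{proof}[Proof of Lemma \ref{lem:labels}]
Write $y=y^j$ and $R=R_j$. We show that $y$ has substantial mass near $v$, and deduce that the sets $U^j_x$ of nearby clients almost coincide.

\emph{Mass near the ball.} Since $r\le b_j$, every client of $X'(v,r)$ lies in a tight ball of radius at most $b_j$. Scan these tight balls by nonincreasing radius, and keep each one that shares no client with those already kept. The kept balls, tripled, cover $X'(v,r)$. Before tripling, their client sets are disjoint subsets of $X'(v,3b_j)$. Since $(v,r)$ is efficient,
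\begin{equation}\label{eq:mass}
\gamma c(r)\le3^p\,y(X'(v,3b_j)).
\end{equation}

\emph{Comparing the sets.} Let $\zeta=\hat r/R$, $Z=X'(v,R+\hat r)$ and $f_z=(1-d(v,z)/R-\zeta)_+$. For $x\in X'(v,\hat r)$, the quantity $(1-d(x,z)/R)_+$ lies in $[f_z,f_z+2\zeta]$, and it vanishes unless $z\in Z$. Put
\[ S=\sum_{z\in Z}y_zf_z^{2p},\qquad S'=\sum_{z\in Z}y_z(f_z+2\zeta)^{2p}. \]
On $X'(v,3b_j)$ we have $f_z\ge1/2$. So \eqref{eq:mass} and \eqref{eq:tilde} give $S\ge\gamma c(\tilde r)/(2\cdot12^p)$. By \eqref{eq:growth}, $y(Z)\le3(5R/\tilde r)^pc(\tilde r)$. Therefore
\[ \big(y(Z)/S\big)^{1/(2p)}\le(6/\gamma)^{1/(2p)}(60R/\tilde r)^{1/2}\le19\,\gamma^{-1/2}(R/\tilde r)^{1/2}. \]
From $\hat r\le3\tilde r+5R/M$ and $b_j/M\le\tilde r\le b_j$, we get
\[ \zeta\,(R/\tilde r)^{1/2}\le3G^{-1/2}+5(G/M)^{1/2}\le4G^{-1/2}. \]
Minkowski's inequality now yields
\[ (S'/S)^{1/(2p)}\le1+2\zeta\big(y(Z)/S\big)^{1/(2p)}\le1+\frac{152}{\sqrt{\gamma G}}\le1+\frac\gamma{4p}, \]
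and so $S'\le(1+\gamma)S$.

Let $I$ and $V$ be the intersection and the union of the sets $U_x^j$ over $x\in X'(v,\hat r)$. Let $a=\Lambda S/c(b_j)$. Since $c(b_j)\le M^pc(\tilde r)$, the choice of $\Lambda$ gives $a\ge n/\gamma$. Thus
\[ |I|\ge a-n\ge(1-\gamma)a>0,\qquad|V|\le(1+\gamma)a,\qquad|V\setminus I|\le4\gamma|I|. \]
In particular, all these clients have labels.

\emph{Hashing.} Each of their labels is either the minimizer in $I$, or an element $e\in V\setminus I$ with $h(e)\le h(e')$ for all $e'\in I$. Fix $e\in V\setminus I$ and condition on $h(e)=i$. The values of $h$ on $I$ remain uniform and $4$-wise independent. The number of them below $i$ has mean $\mu=i|I|/P$ and fourth central moment at most $\mu+3\mu^2$. So this number is zero with probability at most $\min\{1,4/\mu^2\}$. Averaging over $i$, the probability that $h(e)\le h(e')$ for all $e'\in I$ is at most
\[ \frac1P+\int_0^1\min\Big\{1,\frac4{(s|I|)^2}\Big\}\,\mathrm ds\le\frac5{|I|}. \]
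The expected number of labels is therefore at most $1+5|V\setminus I|/|I|\le1+20\gamma$.
\end{proof}

\end{document}
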